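\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\1}{\mathds{1}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Zc}{\mathcal{Z}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}
\renewcommand*{\theassumption}{\Alph{assumption}}
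\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Joint Localization of Directed Polymers with Full Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $(1+1)$-dimensional directed polymers that start from different
points in one random potential. Bakhtin and Dow showed that their endpoint
distributions concentrate in a common bounded region along a set of times of
some positive density. We prove that the density can be taken arbitrarily
close to one, with a region whose size is nonrandom and does not depend on the
starting points. This holds at every temperature, for the simple random walk in
an i.i.d.\ potential and for the Gaussian walk in Gaussian or Poisson
potentials. For these models and for all finite-range lattice walks, we also
obtain joint localization with high probability at each large time, and we show
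that the endpoint distributions merge in total variation. The main step is a
proof of the favorite region conjecture for these models.
\end{abstract}

\maketitle

\section{Introduction}

A {\it directed polymer} is a random walk whose paths are reweighted by the
energy they collect in a random space-time potential. Without the potential, the
endpoint of a path of length $n$ is spread over a region of size $\sqrt n$. With
it, the endpoint distribution may keep most of its mass in a random region whose
size does not grow with $n$. This effect is called localization.

Macroscopic atoms of the endpoint distribution were found in \cite{CH02} and
\cite{CSY03}. By \cite{CV06}, in dimension $1+1$ they are present at every
temperature. Bates and Chatterjee \cite{BC20} proved {\it geometric localization
with positive density}: for each $\delta>0$, a set of bounded diameter carries
mass $1-\delta$ at a positive fraction of times. This was extended to general
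lattice walks in \cite{Bat18} and to continuous space in \cite{BS20}.
Localization of whole paths, in terms of overlap, was studied in \cite{Cha19} and
\cite{Bat21}.

These results allow the mass to be split between distant regions at most times.
The {\it favorite region conjecture} asserts that this does not happen, so that
the endpoint stays at a stochastically bounded distance from one random point.
Its time-averaged form, localization with {\it full density}, is left open in
\cite{BC20}, \cite{Bat18} and \cite{BS20}. As far as we know, the conjecture has
been verified only for exactly solvable models, such as the stationary log-gamma
polymer \cite{CN16} and the continuum polymer \cite{DZ22}, \cite{DGL22}.

Bakhtin and Dow \cite{BD23} introduced {\it joint localization}, in which one
region must serve all polymers started from a bounded set $A$. Their main theorem
derives it from single polymer localization, a path crossing inequality, and a
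nondegeneracy condition. They checked these conditions for the symmetric simple
random walk (SSRW) and the Gaussian random walk (GRW). In their conclusion, the
density $\theta$ of localization times is only known to be positive. Both
$\theta$ and the size $K$ of the region may depend on $A$ and on the realization
of the potential.

\bigskip

Our main result is that every $\theta<1$ can be reached, with a nonrandom $K$
that serves all $A$. On the lattice this range of $\theta$ is optimal. We also
prove a version at each large time, with no averaging. That version covers all
finite-range lattice walks, for which the path crossing inequality may fail. Both
statements rest on two other theorems. The first is the favorite region
conjecture for these models. The second says that point-to-line endpoint
distributions forget the starting point in total variation. Results of the second
kind are known for infinite-volume polymer measures, see \cite{BL19},
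\cite{JR20}, \cite{RSS23}, \cite{JRS26}.

The proof compares two estimates of the total potential in a tube around the
polymer. If an independent replica is often outside the tube, then this total has
a bias of the order of the length of the tube. On the other hand, the polymer is
nearly straight at most scales. Few tubes are therefore needed, and none of them
can have so large a bias. This shows that two replicas stay close, provided that
few starting points compete. An induction on scales for fractional moments of the
endpoint distribution then removes the proviso.

Several ingredients have earlier sources. Comparing a boundary effect with the
fluctuations of the disorder in a planar region goes back to \cite{IM75} and
\cite{AW90}; see also \cite{NP95}. The disorder in a tube around a geodesic is
used in \cite{DEP24} to prove coalescence in first-passage percolation, under a
hypothesis on the limit shape. Our count of tubes is related to the bounds of
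\cite{LS89} and \cite{DW23}, and it uses an elementary case of the square function
estimates of \cite{Dor85} and \cite{Jon90}. Fractional moments are standard for
polymers \cite{CSY03}, \cite{CV06}, and the exchange of paths in
Section~\ref{sec:merging} is a variant of the one in \cite{KM59}.

Our results have three limitations. They concern dimension $1+1$ only. In
continuous space we treat the two classes of potentials given as examples in
\cite{BD23}, and not all the potentials allowed there. Finally, our tail bound is
logarithmic, whereas the continuum polymer has a power law \cite{DGL22}.

\section{Setting and main results}\label{sec:setting}

Let $\X$ be $\Z$ or $\R$, and let $\gamma$ be the counting measure or Lebesgue
measure, respectively. Fix a probability density $p$ with respect to $\gamma$.
For a probability measure $\psi$ on $\X$, let $\PP^n_\psi$ be the law of the
random walk $X=(X_0,\dots,X_n)$ with initial distribution $\psi$ and step
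density $p$.

The potential is an i.i.d.\ sequence of spatially stationary random functions
$F_k:\X\to\R$, with law $\Prb$. The inverse temperature is absorbed into $F$.
Adding a constant to $F$ does not change the polymer measures, so we assume
$\E F_0(0)=0$. We write $\omega=-F$. For a set $\Ac$ of paths, put
\[
Z^n_\psi(\Ac)=\int_{\Ac}e^{\sum_{t=0}^{n-1}\omega_t(X_t)}\,\PP^n_\psi(dX),\qquad
Z^n_\psi=Z^n_\psi(\X^{n+1}),\qquad
\mu^n_\psi(\Ac)=\frac{Z^n_\psi(\Ac)}{Z^n_\psi}.
\]
The endpoint distribution $\rho^n_\psi$ is the law of $X_n$ under $\mu^n_\psi$.
The subscript $a$ stands for $\psi=\delta_a$, and the superscript $m,n$ indicates
paths running from time $m$ to time $n$. Point-to-point partition functions are
given by $Z^{m,n}_{a,y}\,\gamma(dy)=Z_a^{m,n}\rho_a^{m,n}(dy)$.

We work under one of two assumptions. Each specifies a group $G$ of starting
points.

\begin{assumption}[Continuous Case]\label{as:A}
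We have $\X=G=\R$, and $p$ is the standard Gaussian density. One of the following
holds.
\begin{enumerate}
\item[(I)] $\omega_t$ is a Gaussian process with $C^1$ paths. Its covariance
function $Q$ is nonnegative, compactly supported, and not identically zero.
\item[(II)] Up to an additive constant,
$\omega_t(x)=\varsigma\sum_{z\in\Pc_t}u(x-z)$. Here $\varsigma\in\{-1,1\}$ is
fixed, $\Pc_t$ is a Poisson process of constant intensity $\lambda>0$, and
$u\in C^1(\R)$ is nonnegative, compactly supported, and not identically zero.
\end{enumerate}
\end{assumption}

\begin{assumption}[Lattice Case]\label{as:B}
We have $\X=\Z$. The support $\Sc$ of $p$ is finite and has at least two points,
and $G$ is the group generated by $\Sc-\Sc$. The variables $F_k(x)$ are i.i.d.\
and nonconstant, with $\E e^{2|F_0(0)|}<\infty$.
\end{assumption}

The SSRW is the case $p(\pm1)=1/2$, $G=2\Z$, and then Assumption~\ref{as:B} is
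exactly the lattice assumption of \cite{BD23}. Under either assumption, all
partition functions $Z_a^{m,n}$ are finite on one event of probability one
\cite[Theorem~3.1]{BD23}.

Let $B_K(x)=[x-K,x+K]$, and let $\|\cdot\|$ be the total variation norm,
normalized so that probability measures are at distance at most $1$. We write
$\mu[f]=\int f\,d\mu$, and $(X,X')$ denotes a pair of paths under a product
measure. The letters $c,C$ denote positive constants that depend only on $p$ and
$\Prb$ and may vary between formulas.

\begin{definition}[\cite{BD23}]
A family $(\rho_a^n)_{n\ge0,\,a\in A}$ is jointly localized with parameters
$(\delta,K,\theta)$ if
\[
\liminf_{N\to\infty}\frac1N\sum_{n=0}^{N-1}
\1\Big\{\sup_{x\in\R}\inf_{a\in A}\rho_a^n(B_K(x))>1-\delta\Big\}\ge\theta .
\]
\end{definition}

Let $x_n$ be the smallest median of $\rho_0^n$. Our main result is the following.

\begin{theorem}\label{thm:main}
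Suppose that Assumption~\ref{as:A} or~\ref{as:B} holds. There is a constant $C$
such that, for all $\delta,\theta\in(0,1)$, the number
\[
K=\exp\big(C\delta^{-5}(1-\theta)^{-5}\big)
\]
has the following properties.
\begin{enumerate}
\item[(a)] For every bounded $A\subset G$,
\[
\liminf_{n\to\infty}\Prb\Big\{\inf_{a\in A}\rho_a^n(B_K(x_n))>1-\delta\Big\}
\ge\theta .
\]
\item[(b)] Let the walk be the GRW or the SSRW. Then almost surely, for every
bounded $A\subset G$, the family $(\rho_a^n)_{n\ge0,\,a\in A}$ is jointly
localized with parameters $(\delta,K,\theta)$.
\end{enumerate}
\end{theorem}

Part (b) should be compared with Theorems 2.1--2.3 of \cite{BD23}. On the
lattice, $\theta=1$ is impossible for small $\delta$, even for one polymer; see
Remark~\ref{rem:sharp}. We derive Theorem~\ref{thm:main} from the next two
results.

\begin{theorem}\label{thm:single}
Suppose that Assumption~\ref{as:A} or~\ref{as:B} holds. For all $K\ge2$,
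\begin{align}
\sup_{n\ge0}\E\rho_0^n\big(B_K(x_n)^c\big)&\le C(\log K)^{-1/5},
\label{eq:single-mean}\\
\limsup_{N\to\infty}\frac1N\sum_{n=0}^{N-1}\rho_0^n\big(B_K(x_n)^c\big)
&\le C(\log K)^{-1/5}\quad\text{a.s.},\label{eq:single-as}\\
\limsup_{n\to\infty}\frac1n\sum_{t=0}^{n-1}
\E(\mu_0^n)^{\otimes2}\{|X_t-X'_t|>K\}&\le C(\log K)^{-1/5}.
\label{eq:single-path}
\end{align}
\end{theorem}

Bound \eqref{eq:single-mean} is the favorite region property, and
\eqref{eq:single-as} gives localization with density arbitrarily close to one.
Bound \eqref{eq:single-path} says that two replicas are close along most of their
length.

\begin{remark}
On the lattice one may center at a mode of $\rho^n_0$. Indeed, if
$\rho_0^n(B_K(x_n))\ge1/2$, then a mode has mass at least $1/(4K+2)$. It then
lies in $B_{K'}(x_n)$ whenever $\rho_0^n(B_{K'}(x_n)^c)<1/(4K+2)$. So the distance
from the mode to $x_n$ is tight. The endpoint distribution of \cite{BC20} includes
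the potential at the last site. It is the law of $X_n$ under $\mu_0^{n+1}$, and
since the steps are bounded, our results apply to it as well.
\end{remark}

\begin{theorem}\label{thm:merging}
Suppose that Assumption~\ref{as:A} or~\ref{as:B} holds, and let $a,b\in G$. Then
$\E\|\rho_a^n-\rho_b^n\|\to0$ as $n\to\infty$. Moreover,
$\frac1N\sum_{n<N}\|\rho_a^n-\rho_b^n\|\to0$ almost surely on the event
\begin{equation}\label{eq:ratio}
\sup_n\big|\log (Z_a^n/Z_b^n)\big|<\infty .
\end{equation}
\end{theorem}

In Section~\ref{sec:joint} we deduce Theorem~\ref{thm:main} from
Theorems~\ref{thm:single} and~\ref{thm:merging}. Section~\ref{sec:replica}
contains the main estimate on two replicas. We use it to prove
Theorem~\ref{thm:single} in Section~\ref{sec:single} and
Theorem~\ref{thm:merging} in Section~\ref{sec:merging}.

\section{Derivation of Joint Localization}\label{sec:joint}

We need two known facts. Neither is used in the proof of
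Theorem~\ref{thm:single}.

\begin{proposition}[\cite{BL19}, \cite{BD23}]\label{prop:known}
\ 
\begin{enumerate}
\item[(i)] Under Assumption~\ref{as:A}, and for the SSRW under
Assumption~\ref{as:B}, the event \eqref{eq:ratio} has probability one for all
$a,b\in G$.
\item[(ii)] Under Assumption~\ref{as:A}, almost surely,
$a\mapsto\rho_a^n((-\infty,y])$ is nonincreasing for all $n$ and $y$.
\end{enumerate}
\end{proposition}

For the GRW, (i) is contained in \cite[Theorem~5.1]{BD23}, a consequence of
\cite[Theorem~3.2]{BL19}. For the SSRW it is \cite[Lemma~6.3]{BD23}, which relies
on \cite{JR20}. Part (ii) is \cite[Lemma~4.1 and Section~5.1]{BD23}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to treat the countably many sets $A=G\cap[-k,k]$, $k\in\N$. Let
$\Delta_n=\sum_{a\in A\cap\Z}\|\rho_a^n-\rho_0^n\|$. We claim that
\[
\sup_{a\in A}\rho_a^n\big(B_K(x_n)^c\big)\le\rho_0^n\big(B_K(x_n)^c\big)+\Delta_n.
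\]
On the lattice this is immediate. In the continuous case it follows from
Proposition~\ref{prop:known}(ii), which bounds the left-hand side by
\[
\rho_{-k}^n((-\infty,x_n-K))+\rho_k^n((x_n+K,\infty)).
\]
Consequently,
\[
\1\Big\{\inf_{a\in A}\rho_a^n(B_K(x_n))\le1-\delta\Big\}
\le\delta^{-1}\Big(\rho_0^n\big(B_K(x_n)^c\big)+\Delta_n\Big).
\]
Choose the constant in the definition of $K$ so that $K\ge2$ and the right-hand
sides in Theorem~\ref{thm:single} are at most $\delta(1-\theta)$. By
Theorem~\ref{thm:merging}, $\E\Delta_n\to0$, so (a) follows from
\eqref{eq:single-mean}. For the GRW and the SSRW, Theorem~\ref{thm:merging} and
Proposition~\ref{prop:known}(i) give $\frac1N\sum_{n<N}\Delta_n\to0$ a.s., so (b)
follows from \eqref{eq:single-as}.
\end{proof}

The same proof gives (b) for any walk in Assumption~\ref{as:B} for which
\eqref{eq:ratio} holds almost surely for all $a,b\in G$.

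\section{An Estimate on Two Replicas}\label{sec:replica}

\subsection{Derivation of the estimate from two lemmas}

Fix a constant $V\ge1$. Its value is chosen in Section~\ref{sec:sparse} and
depends only on the model. We call a path $X=(X_0,\dots,X_T)$ {\it regular} if
\[
\sum_{t=1}^T(X_t-X_{t-1})^2\le VT .
\]
By the Cauchy--Schwarz inequality, a regular path satisfies
\begin{equation}\label{eq:variation}
\sum_{t=1}^T|X_t-X_{t-1}|\le\sqrt V\,T .
\end{equation}

Let $\Ic\subset\Z$ be finite, and let $\Gamma$ be the set of regular paths with
$\lfloor X_0\rfloor\in\Ic$. Let $\psi$ be a nonrandom probability measure with
$\PP_\psi^T(\Gamma)>0$. Put $\Gamma_y=\Gamma\cap\{\lfloor X_T\rfloor=y\}$ and
$Z_y=Z_\psi^T(\Gamma_y)$. For $\alpha\in(0,1]$, define a probability measure on
$\Gamma$ by
\begin{equation}\label{eq:nu}
\nu(\Ac)=\frac1{\Zc}\sum_yZ_y^{\alpha-1}Z_\psi^T(\Ac\cap\Gamma_y),\qquad
\Zc=\sum_yZ_y^\alpha .
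\end{equation}
The sums run over the finitely many $y$ with $\PP_\psi^T(\Gamma_y)>0$. Thus
$\nu(\Gamma_y)=Z_y^\alpha/\Zc$, and for $\alpha=1$ the measure $\nu$ is
$\mu^T_\psi$ conditioned on $\Gamma$. For two paths, let
\[
D_R=\#\{0\le t<T:\ |X_t-X'_t|>R\}.
\]

From now on, $J$ denotes an integer larger than a constant $J_0$ that depends
only on the model. We increase $J_0$ finitely many times without comment.

\begin{proposition}\label{prop:replica}
Let $T$ be a positive multiple of $8^J$, and let $\#\Ic\le\exp(4^{-J}T)$. Then,
for every $\alpha\in(0,1]$,
\[
\E\nu^{\otimes2}[D_{8^J}]\le C\alpha^{-1}J^{-1/5}T .
\]
\end{proposition}

Let $v=Q$ in the Gaussian case, $v=u$ in the Poisson case, and $v=\1_{\{0\}}$ on
the lattice. Fix $M\ge1$ such that $v$ vanishes outside $[-M,M]$.

A {\it tube} is a sequence $U=(U_t)_{0\le t<T}$ of compact intervals with lengths
$|U_t|\ge1$. Its area is $|U|=\sum_t|U_t|$. It {\it surrounds} $X$ if
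$B_M(X_t)\subset U_t$ for all $t<T$. In the lattice and Gaussian cases, its weight
is
\[
W(U)=\sum_{t<T}\int_{U_t}\omega_t(x)\,\gamma(dx).
\]
In the Poisson case we put
$W(U)=\varsigma\sum_{t<T}\big(\#(\Pc_t\cap U_t)-\lambda|U_t|\big)$ instead. In
each case,
\begin{equation}\label{eq:mgf}
\E e^{sW(U)}\le e^{Cs^2|U|},\qquad 0\le s\le1 .
\end{equation}
Indeed, $W(U)$ is, respectively, a sum of at most $2|U|$ independent copies of
$\omega_0(0)$, a centered Gaussian variable with variance at most $|U|\int Q$, or,
up to sign, a centered Poisson variable with parameter $\lambda|U|$.

\begin{lemma}\label{lem:cover}
Let $T$ be a positive multiple of $8^J$. There are families of tubes $\Uc_j$,
$J<j\le2J$, with
\[
\log\#\Uc_j\le C2^{-j}T\log J,\qquad |U|\le CJ^{-1/2}2^jT\quad(U\in\Uc_j),
\]
such that every regular path with $X_0\in[0,1)$ is surrounded by a tube from one
of these families.
\end{lemma}

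\begin{lemma}\label{lem:bias}
Let $X\mapsto U(X)$ be a nonrandom measurable map on $\Gamma$ with finitely many
values, such that $U(X)$ is a tube surrounding $X$. Then
\[
\E\nu[W(U(X))]\ge c\,\alpha\sum_{t<T}
\E\nu^{\otimes2}\{\dist(X'_t,U_t(X))>M\}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:replica}]
Let $\Uc_j'$ consist of the spatial translates of the tubes of $\Uc_j$ by the
elements of $\Ic$, and let $\Uc=\bigcup_j\Uc_j'$. Fix $j$ and put $\ell=2^j$ and
$s=J^{1/4}/\ell\le1$. Note that $\log\#\Ic\le T/\ell$, and that
$s^2|U|\le CT/\ell$ for $U\in\Uc'_j$. By \eqref{eq:mgf} and the inequality
$x_+\le s^{-1}e^{sx}$,
\[
\sum_{U\in\Uc_j'}\E\big(W(U)-J^{-1/5}T\big)_+
\le\frac1s\exp\Big(\frac T\ell\big(C\log J+C-J^{1/20}\big)\Big)\le\ell .
\]
Summing over $j$ and using $T\ge8^J$, we get
\begin{equation}\label{eq:max}
\E\max_{U\in\Uc}W(U)\le J^{-1/5}T+2\cdot4^J\le2J^{-1/5}T .
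\end{equation}

For $X\in\Gamma$, let $U(X)$ be the first tube surrounding $X$ in a fixed
enumeration of $\Uc$. If $|X_t-X'_t|>8^J$, then either $\dist(X'_t,U_t(X))>M$ or
$|U_t(X)|>8^J-M$. By Lemma~\ref{lem:bias} and \eqref{eq:max}, the mean number of
times of the first kind is at most $C\alpha^{-1}J^{-1/5}T$. The number of times of
the second kind is at most $|U(X)|/(8^J-M)\le C2^{-J}T$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cover}}

We first find a scale at which $X$ is nearly straight. For $0\le i\le2J$, let
$X^{(i)}:[0,T]\to\R$ be the linear interpolation of $X$ between the multiples of
$2^i$. We identify $X$ with $X^{(0)}$, and we call the intervals between
consecutive multiples of $2^i$ the $i$-blocks.

The derivative of $X^{(i)}$ is obtained by averaging that of $X$ over $i$-blocks.
Hence the functions $f_i=X^{(i-1)}-X^{(i)}$ have orthogonal derivatives, and the
numbers $e_i=\int_0^T(f_i')^2$ satisfy $\sum_ie_i\le VT$. Define a norm by
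\[
\|f\|_j^2=\sum_{j\text{-blocks }I}\ \sup_I|f|^2 .
\]
On each $i$-block, $f_i$ is a symmetric tent function. A tent of height $d$
contributes $4d^2/2^i$ to $e_i$. So $\|f_i\|_j^2\le\|f_i\|_i^2=2^ie_i/4$ for
$i\le j$, and
\[
2^{-j/2}\|X-X^{(j)}\|_j\le\frac12\sum_{i=1}^j2^{(i-j)/2}e_i^{1/2}.
\]
Young's convolution inequality gives
$\sum_{j=1}^{2J}2^{-j}\|X-X^{(j)}\|_j^2\le3VT$. Thus there is $j\in(J,2J]$ such
that
\begin{equation}\label{eq:straight}
\|X-X^{(j)}\|_j^2\le3Vmr^2,\qquad\text{where }\
\ell=2^j,\quad m=T/\ell,\quad r=J^{-1/2}\ell .
\end{equation}
Since $J$ is large, $r\ge M\ge1$.

We now encode $X$ by the integers
\[
a_k=\lfloor X_{k\ell}/r\rfloor,\qquad
d_k=\Big\lceil r^{-1}\sup_{[(k-1)\ell,k\ell]}|X-X^{(j)}|\Big\rceil,
\qquad 1\le k\le m,
\]
and $a_0=\lfloor X_0/r\rfloor=0$. By \eqref{eq:variation}, \eqref{eq:straight},
and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:code}
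\sum_{k=1}^m|a_k-a_{k-1}|\le(\sqrt{VJ}+1)m,\qquad
\sum_{k=1}^md_k\le(\sqrt{3V}+1)m .
\end{equation}
For $(k-1)\ell\le t<k\ell$, let $U_t$ be the interval of radius $(d_k+2)r$ whose
center is the linear interpolation between $ra_{k-1}$ and $ra_k$. The distance
from $X_t$ to this center is at most $(d_k+1)r$, so $U$ surrounds $X$.

Let $\Uc_j$ consist of the tubes built in this way from all codes satisfying
\eqref{eq:code}. Each has area $2r\ell\sum_k(d_k+2)\le CrT$. For $h\ge1$, the
number of vectors in $\Z^m$ with $\ell^1$-norm at most $hm$ is at most
$e^m(\sum_{k\in\Z}e^{-|k|/h})^m\le(3eh)^m$. Hence $\log\#\Uc_j\le Cm\log J$. \qed

\subsection{Proof of Lemma~\ref{lem:bias}}

Let $\Lambda$ be a bounded interval containing all the intervals $U_t(X)$. Fix
$t<T$ and $x\in\Lambda\cap\X$. For $s\in\R$, let $\nu_s$, $Z_y(s)$, $\Zc(s)$ be the
objects in \eqref{eq:nu} after $\omega_t$ is replaced by
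$\omega_t+sv(\cdot-x)$. Put
\[
\Phi(s)=\nu_s\{x\notin U_t(X)\},\qquad \Theta(s)=\Phi(s)\,\nu_s[v(X_t-x)].
\]
We suppress the dependence of $\Phi$ and $\Theta$ on $(t,x)$.

If $x\notin U_t(X)$, then $v(X_t-x)=0$, so the Gibbs weight of $X$ does not depend
on $s$. Therefore
\[
\Phi(s)=\Zc(s)^{-1}\sum_yZ_y(s)^{\alpha-1}\widehat Z_y
\]
with numbers $\widehat Z_y\ge0$ that do not depend on $s$. Each
$Z_y(s)^{\alpha-1}$ is nonincreasing, and
$(\log\Zc)'(s)=\alpha\nu_s[v(X_t-x)]$. It follows that
\begin{equation}\label{eq:derivative}
-\Phi'(s)\ge\alpha\Theta(s).
\end{equation}
On $\Gamma_y$, the density $d\nu_s/d\nu_0$ is the product of $e^{sv(X_t-x)}$ and
\[
\big(Z_y(s)/Z_y(0)\big)^{\alpha-1}\big(\Zc(s)/\Zc(0)\big)^{-1}.
\]
The first factor lies between $1$ and $e^{s\|v\|_\infty}$, and the second between
$1$ and $e^{-s\|v\|_\infty}$. The same is true for increments from any other value
of $s$. Hence $|\Phi'|\le\|v\|_\infty$ and
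\begin{equation}\label{eq:harnack}
\Theta(s)\le e^{2\|v\|_\infty|s-s'|}\,\Theta(s'),\qquad s,s'\in\R .
\end{equation}

We claim that
\begin{equation}\label{eq:bias}
\E\nu[W(U(X))]\ge c\,\alpha\sum_{t<T}\int_\Lambda\E\Theta(0)\,\gamma(dx).
\end{equation}
In the lattice and Gaussian cases, write $\zeta=\omega_t(x)$. Since $\E\zeta=0$,
the left-hand side of \eqref{eq:bias} equals
$-\sum_t\int_\Lambda\E[\zeta\Phi(0)]\gamma(dx)$.

On the lattice, $\Phi(-\zeta)$ and $\Theta(-\zeta)$ are computed with $\omega_t(x)$
set to zero, so they are independent of $\zeta$. By \eqref{eq:derivative} and
\eqref{eq:harnack},
\begin{align*}
-\E[\zeta\Phi(0)]=\E\big[\zeta(\Phi(-\zeta)-\Phi(0))\big]
&\ge\alpha\,\E[\zeta^2e^{-2|\zeta|}]\,\E\Theta(-\zeta)\\
&\ge\alpha\,\frac{\E[\zeta^2e^{-2|\zeta|}]}{\E e^{2|\zeta|}}\,\E\Theta(0).
\end{align*}

In the Gaussian case, the Cameron--Martin formula gives
$\E\Phi(s)=\E[\Phi(0)e^{s\zeta-s^2Q(0)/2}]$. Differentiating at $s=0$, we get
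$-\E[\zeta\Phi(0)]=-\E\Phi'(0)\ge\alpha\E\Theta(0)$.

In the Poisson case, adding the point $x$ to $\Pc_t$ amounts to taking
$s=\varsigma$. By the Mecke formula, the left-hand side of \eqref{eq:bias} equals
$\lambda\sum_t\int_\Lambda\varsigma\,\E[\Phi(0)-\Phi(\varsigma)]\,dx$. Here
\[
\varsigma(\Phi(0)-\Phi(\varsigma))=-\int_0^1\Phi'(\varsigma s)\,ds
\ge\alpha e^{-2\|v\|_\infty}\Theta(0).
\]
This proves \eqref{eq:bias} in all three cases.

Finally, $\Theta(0)=\nu^{\otimes2}[\1\{x\notin U_t(X)\}\,v(X'_t-x)]$. If
$\dist(X'_t,U_t(X))>M$, then $B_M(X'_t)\subset\Lambda\setminus U_t(X)$. In that
case the expression in brackets integrates over $x\in\Lambda$ to
$\int v\,d\gamma>0$. The lemma now follows from \eqref{eq:bias}. \qed

\section{Localization of a Single Polymer}\label{sec:single}

Let $\Fc_n=\sigma(F_k:k<n)$. We often use the following Markov property. The
measure $\rho_\psi^n$ is $\Fc_n$-measurable. Under $\mu_\psi^{n+T}$, the path
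$(X_n,\dots,X_{n+T})$ is a polymer with initial distribution $\rho_\psi^n$ in the
potential $(F_{n+k})_{k\ge0}$, and this potential is independent of $\Fc_n$.

We want to apply Proposition~\ref{prop:replica} to these last $T$ steps, with $T$
independent of $n$. For this we must show that few unit cells carry a
$\rho_\psi^n$-mass larger than $e^{-CT}$.

\subsection{Sparse initial distributions}\label{sec:sparse}

For a probability measure $\psi$ and $\alpha\in(0,1]$, put
\[
\psi_i=\psi([i,i+1)),\qquad S_\alpha(\psi)=\sum_{i\in\Z}\psi_i^\alpha .
\]
This sum is nonincreasing in $\alpha$. We use the scales
\[
R_J=8^J,\qquad T_J=R_J^{12},\qquad J^+=R_J^{10}.
\]

\begin{definition}
A probability measure $\psi$ is {\it $J$-sparse} if
$S_{1/R_J}(\psi)\le\exp(T_J/R_J)$.
\end{definition}

Choose $c_0>0$ so that $\E e^{\omega_0(0)}\,\E e^{-\omega_0(0)}\le e^{c_0}$ and
$\int e^{|x|}p\,d\gamma\le e^{c_0}$. Let $c_1=3c_0+8$. Since
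$\int e^{x^2/4}p\,d\gamma<\infty$, we can fix $V\ge1$ such that
\[
\PP_0^T\{X\text{ is not regular}\}\le e^{-c_1T},\qquad T\in\N .
\]
Markov's inequality also gives
\begin{equation}\label{eq:walk-tail}
\PP_a^n\{|X_n-X_0|\ge r\}\le e^{c_0n-r}.
\end{equation}
By Jensen's inequality, $\E(Z_\psi^n)^{-\sigma}\le(\E e^{-\sigma\omega_0(0)})^n$
for $\sigma>0$. So for a nonrandom set $\Ac$ and $\sigma\in(0,1]$, the
Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\E\mu_\psi^n(\Ac)\le\E\big[\mu_\psi^n(\Ac)^{\sigma/2}\big]
\le\Big(\E[Z_\psi^n(\Ac)^\sigma]\,\big(\E e^{-\sigma\omega_0(0)}\big)^n\Big)^{1/2}.
\end{equation}
Taking $\sigma=1$, we obtain for all $\alpha\in(0,1]$ that
\begin{equation}\label{eq:annealed}
\E[\mu_\psi^n(\Ac)^\alpha]\le\big(\E[\mu_\psi^n(\Ac)^{1/2}]\big)^\alpha
\le\big(e^{c_0n}\PP_\psi^n(\Ac)\big)^{\alpha/2}.
\end{equation}

\begin{lemma}\label{lem:negligible}
Let $0\le n\le T$, $\alpha\in(0,1]$, and $S_{\alpha/4}(\psi)\le e^{\alpha T}$. Let
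$\Nc$ be a nonrandom set of paths with
$\PP_\psi^n(\Nc\cap\{\lfloor X_0\rfloor=i\})\le e^{-c_1T}$ for all $i\in\Z$. Then
\[
\E\sum_{y\in\Z}\mu_\psi^n\big(\Nc\cap\{\lfloor X_n\rfloor=y\}\big)^\alpha
\le C\alpha^{-1}e^{-\alpha T}.
\]
\end{lemma}

\begin{proof}
Let $q_{iy}=\PP_\psi^n(\Nc\cap\{\lfloor X_0\rfloor=i,\lfloor X_n\rfloor=y\})$. Then
$q_{iy}\le e^{-c_1T}$, and $q_{iy}\le\psi_ie^{c_0T+1-|y-i|}$ by
\eqref{eq:walk-tail}. We use \eqref{eq:annealed}, the subadditivity of
$x\mapsto x^{\alpha/2}$, and the geometric mean of these two bounds. The
expectation in question is then at most
\[
e^{\alpha c_0T/2}\sum_{i,y}q_{iy}^{\alpha/2}
\le e^{\alpha(3c_0-c_1)T/4}\,S_{\alpha/4}(\psi)\sum_{k\in\Z}e^{\alpha(1-|k|)/4}
\le C\alpha^{-1}e^{-\alpha T}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:sparse}
Let $\psi$ be nonrandom and $J$-sparse, and let $T\ge T_J$ be a multiple of $R_J$.
Put $L=2\sqrt V+1$. Then
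\begin{align}
\E(\mu_\psi^T)^{\otimes2}[D_{R_J}]&\le CJ^{-1/5}T,\label{eq:sp-path}\\
\E(\mu_\psi^T)^{\otimes2}\{|X_T-X'_T|>LT\}&\le CJ^{-1/5},\label{eq:sp-end}\\
\Prb\{S_\alpha(\rho_\psi^T)>7LT\}&\le C\alpha^{-1}J^{-1/5},
\qquad 1/J\le\alpha\le1.\label{eq:sp-moment}
\end{align}
\end{proposition}

\begin{proof}
Let $\sigma=1/R_J$, so that $S_\sigma(\psi)\le e^{\sigma T}$. Let
$\Ic=\{i:\psi_i\ge e^{-c_1T}\}$. Then
\[
\#\Ic\le e^{\sigma(c_1+1)T}\le\exp(4^{-J}T).
\]
The set $\Ic$ is not empty, since otherwise
$1=\sum_i\psi_i\le e^{-(1-\sigma)c_1T}e^{\sigma T}<1$. Define $\Gamma$ and $\nu$ as
in Section~\ref{sec:replica}, with $\alpha\in[1/J,1]$. Then
$\PP^T_\psi(\Gamma)>0$, and Proposition~\ref{prop:replica} applies.

By \eqref{eq:variation}, two regular paths with $|X_T-X'_T|>LT$ are at distance
more than $T\ge R_J$ at all times. Hence
\begin{equation}\label{eq:nu-end}
\E\nu^{\otimes2}\{|X_T-X'_T|>LT\}\le T^{-1}\E\nu^{\otimes2}[D_{R_J}]
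\le C\alpha^{-1}J^{-1/5}.
\end{equation}
Since $\alpha/4\ge\sigma$, Lemma~\ref{lem:negligible} applies to $\Nc=\Gamma^c$.
It gives
\begin{equation}\label{eq:rest}
\E\sum_y\mu_\psi^T\big(\Gamma^c\cap\{\lfloor X_T\rfloor=y\}\big)^\alpha
\le C\alpha^{-1}e^{-\alpha T}\le C\alpha^{-1}J^{-1/5}.
\end{equation}
With $\alpha=1$, these two displays imply \eqref{eq:sp-path} and
\eqref{eq:sp-end}.

For general $\alpha$ we apply Markov's inequality to both displays. Outside an
event of probability $C\alpha^{-1}J^{-1/5}$, the sum in \eqref{eq:rest} is at most
$1$ and $\nu^{\otimes2}\{|X_T-X'_T|\le LT\}\ge1/2$. Then some interval of length
$2LT$ contains $X_T$ with $\nu$-probability at least $1/2$. This interval meets at
most $3LT$ unit cells, so $Z_y^\alpha/\Zc\ge1/(6LT)$ for some $y$. Thus
$\Zc\le6LT(Z_\psi^T)^\alpha$, and by subadditivity,
\[
S_\alpha(\rho_\psi^T)\le\Zc\,(Z_\psi^T)^{-\alpha}+1\le7LT.\qedhere
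\]
\end{proof}

\subsection{Induction on scales}

In this subsection $\psi=\frac12(\delta_a+\delta_b)$, where $a,b\in\X$ may
coincide.

We need a concentration bound. Let $Y_n\in[0,1]$ be $\Fc_n$-measurable, and let
$1\le\tau\le N^{1/3}$ be an integer. Applying Azuma's inequality on each residue
class modulo $\tau$, we get
\begin{equation}\label{eq:azuma}
\Prb\Big\{\Big|\sum_{\tau\le n<N}\big(Y_n-\E[Y_n\,|\,\Fc_{n-\tau}]\big)\Big|
>N^{5/6}\Big\}\le2\tau e^{-N^{2/3}/(2\tau)}\le2Ne^{-N^{1/3}/2}.
\end{equation}

\begin{proposition}\label{prop:induction}
For every $n$, the probability that $\rho_\psi^n$ is not $J$-sparse is at most
$C/R_J$. Almost surely, the set of $n$ for which $\rho_\psi^n$ is not $J$-sparse
has upper density at most $C/R_J$.
\end{proposition}

\begin{proof}
Define $J(0)=J$ and $J(k+1)=J(k)^+$. Write
\[
r_k=R_{J(k)},\qquad \tau_k=T_{J(k+1)}=8^{12r_k^{10}}.
\]
Let $I_k(n)$ be the indicator that $\rho_\psi^n$ is not $J(k)$-sparse, that is,
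that $S_{1/r_k}(\rho^n_\psi)>\exp(r_k^{11})$.

We first pass from one scale to the next smaller one. We apply
\eqref{eq:sp-moment} with $J(k+1)$ in place of $J$, with $T=\tau_k$, and with
$\alpha=1/r_k=J(k+1)^{-1/10}$. Its right-hand side is then $C/r_k$. Since
$7L\tau_k\le\exp(r_k^{11})$, the Markov property gives
\begin{equation}\label{eq:step}
\E\big[I_k(n)\big(1-I_{k+1}(n-\tau_k)\big)\,\big|\,\Fc_{n-\tau_k}\big]\le C/r_k,
\qquad n\ge\tau_k .
\end{equation}

Next we treat short polymers. Let $n\le T:=\tau_k^3$, $\alpha=1/r_k$, and
$\Nc=\{|X_n-X_0|>(c_0+c_1)T\}$. Lemma~\ref{lem:negligible} applies, by
\eqref{eq:walk-tail} and because $S_{\alpha/4}(\psi)\le2$. The paths outside $\Nc$
end in at most $CT$ unit cells. So, outside an event of probability
$Cr_ke^{-T/r_k}$, we have $S_\alpha(\rho_\psi^n)\le CT+1\le\exp(r_k^{11})$. Thus
\begin{equation}\label{eq:short}
\E I_k(n)\le e^{-\tau_k},\qquad n\le\tau_k^3 .
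\end{equation}

If $n>\tau_k^3$, then $\E I_k(n)\le C/r_k+\E I_{k+1}(n-\tau_k)$ by
\eqref{eq:step}. We iterate this until \eqref{eq:short} applies, which takes
finitely many steps. The result is $\E I_0(n)\le C\sum_k1/r_k\le C/R_J$.

For the second claim, let $m=m(N)$ be the least $k$ with $N\le\tau_k^3$. Then
$m\le\log N$, and $\tau_k<N^{1/3}$ for $k<m$. By \eqref{eq:step} and
\eqref{eq:azuma}, for each $k<m$ the inequality
\[
\sum_{n<N}I_k(n)\le\tau_k+CN/r_k+N^{5/6}+\sum_{n<N}I_{k+1}(n)
\]
fails with probability at most $2Ne^{-N^{1/3}/2}$. By \eqref{eq:short}, the
equality $\sum_{n<N}I_m(n)=0$ fails with probability at most $Ne^{-N^{1/3}}$. By
the Borel--Cantelli lemma, almost surely for all large $N$,
\[
\sum_{n<N}I_0(n)\le CN/R_J+2N^{5/6}\log N.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:transfer}
Let $T\in\N$ and $\varepsilon>0$, and let $Y_n\in[0,1]$ be $\Fc_n$-measurable.
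Suppose that, for every $n$, $\E[Y_{n+T}\,|\,\Fc_n]\le\varepsilon$ on the event that
$\rho_\psi^n$ is $J$-sparse. Then
\[
\sup_{n\ge T}\E Y_n\le\varepsilon+C/R_J,\qquad
\limsup_{N\to\infty}\frac1N\sum_{n<N}Y_n\le\varepsilon+C/R_J\quad\text{a.s.}
\]
\end{corollary}

\begin{proof}
We have $\E[Y_{n+T}\,|\,\Fc_n]\le\varepsilon+I_0(n)$. Now use
Proposition~\ref{prop:induction}, together with \eqref{eq:azuma} and the
Borel--Cantelli lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:single}}

We may assume that $K$ is large. Let $J$ be the largest integer with
$\max\{L,2(c_0+c_1)\}\,T_J\le K$. Then $J\ge c\log K$. Put
\[
Y_n=(\mu_0^n)^{\otimes2}\{|X_n-X'_n|>K\}.
\]
Since $x_n$ is a median, $\rho_0^n(B_K(x_n)^c)\le2Y_n$.

By \eqref{eq:sp-end} and the Markov property, Corollary~\ref{cor:transfer} applies
with $\psi=\delta_0$, $T=T_J$, and $\varepsilon=CJ^{-1/5}$. This proves
\eqref{eq:single-as}, and also the bound in \eqref{eq:single-mean} for $n\ge T_J$.
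For $n<T_J$, \eqref{eq:walk-tail} and \eqref{eq:annealed} give
$\E Y_n\le2\E\mu_0^n\{|X_n|>K/2\}\le2e^{-T_J}$. This completes the proof of
\eqref{eq:single-mean}.

For \eqref{eq:single-path}, let $n\ge T_J$ and $T=R_J\lfloor n/R_J\rfloor$. By
Proposition~\ref{prop:induction}, $\rho_0^{n-T}$ is $J$-sparse with probability at
least $1-C/R_J$. We apply \eqref{eq:sp-path} to the last $T$ steps and use
$K\ge R_J$. This bounds the sum in \eqref{eq:single-path} by $R_J+CJ^{-1/5}n$. \qed

\begin{remark}\label{rem:sharp}
Under Assumption~\ref{as:B}, localization with $\delta\le1/9$ and $\theta=1$ fails
almost surely for every $K$. To see this, fix $w\ge\E e^{\omega_0(0)}$ in the
support of $e^{\omega_0(0)}$. Fix $T$ such that $\PP_0^T\{X_T\in B_K(y)\}\le1/10$
for all $y$.

Suppose that $\rho_0^n(B_K(x))>1-\delta$, and start the polymer from $\rho^n_0$ at
time $n$. Consider the sites reachable from $B_K(x)$ during $[n,n+T)$. With
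conditional probability bounded below, $e^{\omega}$ is within a factor $2^{1/T}$ of
$w$ at all of them. On this event, the paths from $B_K(x)$ have total weight at
least $\frac49w^T$, and at most $\frac25$ of that weight ends in any ball of radius
$K$. The other paths have conditional mean weight at most $\frac29w^T$. With
conditional probability at least $1/2$, their weight is at most $\frac49w^T$, and
then $\sup_y\rho_0^{n+T}(B_K(y))\le0.7$.

So each localization time is followed, $T$ steps later, by a failure with
conditional probability bounded below. By \eqref{eq:azuma}, localization times
cannot have density one.
\end{remark}

\section{Merging of Endpoint Distributions}\label{sec:merging}

\subsection{Proof of Theorem~\ref{thm:merging}}

We measure the memory of the starting point by
\[
\chi_T(\psi)=(\mu_\psi^T)^{\otimes2}\big[\|\rho_{X_0}^T-\rho_{X'_0}^T\|\big].
\]

\begin{proposition}\label{prop:forget}
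For every $J$ there is $T\in\N$ such that $\E\chi_T(\psi)\le CJ^{-1/5}$ for all
nonrandom $J$-sparse measures $\psi$ supported on a coset of $G$.
\end{proposition}

We first derive the theorem from this proposition. Let
$\psi=\frac12(\delta_a+\delta_b)$ and $w_n=Z_a^n/(Z_a^n+Z_b^n)$. Then
$\mu_\psi^n=w_n\mu_a^n+(1-w_n)\mu_b^n$, and $\rho_\psi^n$ is supported on a coset
of $G$. Put
\[
Y_n=w_n(1-w_n)\|\rho_a^n-\rho_b^n\| .
\]
We have $\rho_a^{n+T}=\mu_a^{n+T}[\rho_{X_n}^{n,n+T}]$, and likewise for $b$. By
convexity of the norm,
\begin{align*}
Y_{n+T}&\le w_{n+T}(1-w_{n+T})\,(\mu_a^{n+T}\otimes\mu_b^{n+T})
\big[\|\rho_{X_n}^{n,n+T}-\rho_{X'_n}^{n,n+T}\|\big]\\
&\le(\mu_\psi^{n+T})^{\otimes2}
\big[\|\rho_{X_n}^{n,n+T}-\rho_{X'_n}^{n,n+T}\|\big].
\end{align*}
The last expression is $\chi_T(\rho_\psi^n)$, computed in the potential
$(F_{n+k})_{k\ge0}$. By Proposition~\ref{prop:forget},
Corollary~\ref{cor:transfer} applies with $\varepsilon=CJ^{-1/5}$. Since $J$ is
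arbitrary, $\E Y_n\to0$ and $\frac1N\sum_{n<N}Y_n\to0$ a.s.

On the event \eqref{eq:ratio}, $w_n(1-w_n)$ is bounded away from zero. This proves
the second claim of the theorem. The first claim follows once we know that
$\log(Z_a^n/Z_b^n)$ is tight. Under Assumption~\ref{as:A}, this holds by
Proposition~\ref{prop:known}(i).

On the lattice we use a standard stationarity argument. Since $a-b\in G$, there is
a space-time point $(k,x)$ that the walk can reach from both $(0,a)$ and $(0,b)$.
For $n\ge k$, put
\[
H_a=\log Z_a^n-\log Z_{a,x}^{0,k}-\log Z_x^{k,n}\ge0,
\]
and define $H_b$ in the same way. By stationarity and the conditional Jensen
inequality,
\[
\E H_a=\E\log\frac{Z_0^n}{Z_0^{n-k}}-\E\log Z_{a,x}^{0,k}
\le k\log\E e^{\omega_0(0)}-\E\log Z_{a,x}^{0,k}.
\]
So $\log(Z_a^n/Z_b^n)=H_a-H_b+\log(Z_{a,x}^{0,k}/Z_{b,x}^{0,k})$ is bounded in
$L^1$. \qed

\subsection{Exchanging paths}

Fix times $0\le t_0<\dots<t_m\le T$, and abbreviate
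$z_j(x,y)=Z_{x,y}^{t_j,t_{j+1}}$. For two paths and $0\le j<m$, put
\[
\pi_j=\min\bigg\{1,\
\frac{z_j(X_{t_j},X'_{t_{j+1}})\,z_j(X'_{t_j},X_{t_{j+1}})}
{z_j(X_{t_j},X_{t_{j+1}})\,z_j(X'_{t_j},X'_{t_{j+1}})}\bigg\}.
\]

\begin{lemma}\label{lem:switch}
We have $\chi_T(\psi)\le(\mu_\psi^T)^{\otimes2}\big[\prod_{j<m}(1-\pi_j)\big]$.
\end{lemma}

\begin{proof}
Fix $x,x'$, and write
\[
1=\prod_{j<m}(1-\pi_j)+\sum_{j<m}\pi_j\prod_{i<j}(1-\pi_i).
\]
Multiply $\mu_x^T\otimes\mu_{x'}^T$ by the $j$-th term of the sum, and integrate
out the positions strictly between times $t_j$ and $t_{j+1}$. In the resulting
density, the only factor that links the times up to $t_j$ with the times from
$t_{j+1}$ on is the minimum of the numerator and the denominator in $\pi_j$. So
this measure is invariant under exchanging the parts of the two paths from time
$t_{j+1}$ on. In particular, $X_T$ and $X'_T$ have the same marginal under it.
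Hence
\[
\|\rho_x^T-\rho_{x'}^T\|\le(\mu_x^T\otimes\mu_{x'}^T)
\Big[\prod_{j<m}(1-\pi_j)\Big].
\]
It remains to integrate over the law of $(X_0,X'_0)$ under
$(\mu_\psi^T)^{\otimes2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:forget}}

Write $R=R_J$ and $\mu=\mu_\psi^T$. The number $T$ will be a large multiple of
$R$, with $T\ge T_J$.

\subsubsection{The continuous case}
Take $t_j=j$ for $0\le j<T$. Since $z_j(x,y)=e^{\omega_j(x)}p(y-x)$,
\[
\pi_j=\min\big\{1,\ e^{-(X_j-X'_j)(X_{j+1}-X'_{j+1})}\big\}.
\]
If $D_R\le T/4$, then $\pi_j\ge e^{-R^2}$ for at least $T/2-1$ indices $j$. By
Lemma~\ref{lem:switch} and \eqref{eq:sp-path},
\[
\E\chi_T(\psi)\le CJ^{-1/5}+(1-e^{-R^2})^{T/2-1},
\]
and it suffices to take $T$ large.

\subsubsection{The lattice case}
Here two close paths may be impossible to exchange if they move at an extreme
speed, so we must also control the speed. Let $s_-=\min\Sc$, $s_+=\max\Sc$, and
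$q=s_+-s_-$. Let $p_{\min}$ and $p_{\max}<1$ be the extreme values of $p$ on $\Sc$.
We use the following elementary fact:
\begin{equation}\label{eq:sumset}
\PP_0^\ell\{X_\ell=x\}>0\quad\text{for all }
x\in(\ell s_-+G)\cap[\ell s_-+q^2,\ \ell s_+-q^2].
\end{equation}
To check it, shift $\Sc$ so that $s_-=0$. Then $\Sc$ generates the group $G/q\Z$,
which has at most $q$ elements. So $x=x'+kq$, where $x'\in[0,q^2]$ is a sum of at
most $q$ elements of $\Sc$ and $0\le k\le\ell-q$. The remaining steps can be taken
to be zero.

Since $\E\omega_0(0)=0$, there are $\sigma\in(0,1)$ and $c_2>0$ with
\[
p_{\max}^\sigma\,\E e^{\sigma\omega_0(0)}\,\E e^{-\sigma\omega_0(0)}=e^{-3c_2}.
\]
Fix $\kappa\in(0,1)$ with $(\#\Sc)^{2\kappa}\le e^{c_2}$. These constants do not
depend on $J$, so we may assume that $1/R\le\min\{\sigma,c_2\}$. Then
$S_\sigma(\psi)\le e^{c_2T}$. Next, choose a multiple $\ell$ of $R$ so large that
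\[
4(\ell\,\#\Sc)^{R+q^2}\le(\#\Sc)^{\kappa\ell/2},
\]
and let $T=(m+1)\ell$ with $m\ge2/\kappa$ large. We discard three bad events.

{\it Distant paths.} By \eqref{eq:sp-path}, there is a nonrandom
$r\in\{0,\dots,\ell-1\}$ with the following property. Among the times
$t_j=r+j\ell$, $0\le j\le m$, the mean number at which $|X_{t_j}-X'_{t_j}|>R$ is at
most $CJ^{-1/5}(m+1)$. Let $\Bc_1$ be the event that there are more than
$\kappa m/8$ such times. Then $\E\mu^{\otimes2}(\Bc_1)\le CJ^{-1/5}$.

{\it Extreme speed.} Call an index $j<m$ {\it inner} if
\[
\ell s_-+q^2+R\le X_{t_{j+1}}-X_{t_j}\le\ell s_+-q^2-R .
\]
If $j$ is not inner, then apart from at most $R+q^2$ exceptions, the steps between
$t_j$ and $t_{j+1}$ all equal $s_+$ or all equal $s_-$. There are at most
$2(\ell\,\#\Sc)^{R+q^2}$ such sequences of $\ell$ steps. Let $\Bc_2$ be the set of
paths with fewer than $\kappa m$ inner indices. The number of paths in $\Bc_2$ with
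a given starting point is at most
\[
(\#\Sc)^{\ell}\cdot2^m(\#\Sc)^{\kappa m\ell}\big(2(\ell\,\#\Sc)^{R+q^2}\big)^m
\le(\#\Sc)^{2\kappa T}\le e^{c_2T}.
\]
By subadditivity,
\[
\E[Z_\psi^T(\Bc_2)^\sigma]\le S_\sigma(\psi)\,e^{c_2T}
\big(p_{\max}^\sigma\,\E e^{\sigma\omega_0(0)}\big)^T .
\]
So \eqref{eq:CS} gives $\E\mu(\Bc_2)\le e^{-c_2T/2}$.

{\it Large potential.} Let $d=R+q\ell$ and
$\omega_t^*(x)=\max_{|y-x|\le d}|\omega_t(y)|$. Let $\Bc_3$ be the set of paths with
$\sum_{t<T}\omega_t^*(X_t)>hT$. Since
$\E e^{\omega_t(x)+\omega_t^*(x)}\le(2d+1)\E e^{2|\omega_0(0)|}$, we have
\[
\E Z_\psi^T(\Bc_3)\le\big(e^{-h}(2d+1)\E e^{2|\omega_0(0)|}\big)^T .
\]
By \eqref{eq:CS} with $\sigma=1$, we can choose $h$, independently of $m$ and
$\psi$, so that $\E\mu(\Bc_3)\le e^{-T}$.

Now suppose that $(X,X')\notin\Bc_1$ and $X\notin\Bc_2\cup\Bc_3$. At most
$\kappa m/4$ indices $j$ have $|X_t-X'_t|>R$ at $t=t_j$ or at $t=t_{j+1}$. At most
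$\kappa m/4$ indices have
\[
\sum_{t_j\le t<t_{j+1}}\omega_t^*(X_t)>h':=4h\ell/\kappa .
\]
So at least $\kappa m/2$ inner indices have neither property. Fix one of them.

Since $\psi$ is supported on a coset of $G$, we have $X_t-X'_t\in G$ for all $t$.
By \eqref{eq:sumset}, all four partition functions in $\pi_j$ are therefore
positive. Every path that contributes to them stays within distance $d$ of $X$.
Hence each of the four lies in $[p_{\min}^\ell e^{-h'},e^{h'}]$, and
$\pi_j\ge p_{\min}^{2\ell}e^{-4h'}$. Lemma~\ref{lem:switch} now gives
\[
\E\chi_T(\psi)\le CJ^{-1/5}+e^{-c_2T/2}+e^{-T}
+\big(1-p_{\min}^{2\ell}e^{-4h'}\big)^{\kappa m/2}.
\]
The numbers $\ell$ and $h'$ depend on neither $m$ nor $\psi$, so taking $m$ large
completes the proof. \qed

\begin{thebibliography}{DGL22}

\bibitem[AW90]{AW90} M.~Aizenman and J.~Wehr, Rounding effects of quenched
randomness on first-order phase transitions, {\it Comm. Math. Phys.} 130 (1990).

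\bibitem[Bat18]{Bat18} E.~Bates, Localization of directed polymers with general
reference walk, {\it Electron. J. Probab.} 23 (2018).

\bibitem[Bat21]{Bat21} E.~Bates, Full-path localization of directed polymers,
{\it Electron. J. Probab.} 26 (2021).

\bibitem[BC20]{BC20} E.~Bates and S.~Chatterjee, The endpoint distribution of
directed polymers, {\it Ann. Probab.} 48 (2020), 817--871.

\bibitem[BD23]{BD23} Y.~Bakhtin and D.~Dow, Joint localization of directed
polymers, {\it Electron. J. Probab.} 28 (2023). Statement numbers refer to the
version of November 2022, arXiv:2211.05916.

\bibitem[BL19]{BL19} Y.~Bakhtin and L.~Li, Thermodynamic limit for directed
polymers and stationary solutions of the Burgers equation, {\it Comm. Pure Appl.
Math.} 72 (2019).

\bibitem[BS20]{BS20} Y.~Bakhtin and D.~Seo, Localization of directed polymers in
continuous space, {\it Electron. J. Probab.} 25 (2020), no.~142.

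\bibitem[CH02]{CH02} P.~Carmona and Y.~Hu, On the partition function of a directed
polymer in a Gaussian random environment, {\it Probab. Theory Related Fields} 124
(2002).

\bibitem[Cha19]{Cha19} S.~Chatterjee, Proof of the path localization conjecture
for directed polymers, {\it Comm. Math. Phys.} 370 (2019).

\bibitem[CN16]{CN16} F.~Comets and V.-L.~Nguyen, Localization in log-gamma
polymers with boundaries, {\it Probab. Theory Related Fields} 166 (2016).

\bibitem[CSY03]{CSY03} F.~Comets, T.~Shiga, and N.~Yoshida, Directed polymers in a
random environment: path localization and strong disorder, {\it Bernoulli} 9
(2003).

\bibitem[CV06]{CV06} F.~Comets and V.~Vargas, Majorizing multiplicative cascades
for directed polymers in random media, {\it ALEA} 2 (2006).

\bibitem[DEP24]{DEP24} B.~Dembin, D.~Elboim, and R.~Peled, Coalescence of
geodesics and the BKS midpoint problem in planar first-passage percolation,
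{\it Geom. Funct. Anal.} 34 (2024).

\bibitem[DGL22]{DGL22} A.~Dunlap, Y.~Gu, and L.~Li, Localization length of the
$1+1$ continuum directed random polymer, arXiv:2211.07318.

\bibitem[Dor85]{Dor85} J.~R.~Dorronsoro, A characterization of potential spaces,
{\it Proc. Amer. Math. Soc.} 95 (1985).

\bibitem[DW23]{DW23} J.~Ding and M.~Wirth, Correlation length of the
two-dimensional random field Ising model via greedy lattice animal, {\it Duke
Math. J.} 172 (2023).

\bibitem[DZ22]{DZ22} S.~Das and W.~Zhu, Localization of the continuum directed
random polymer, arXiv:2203.03607.

\bibitem[IM75]{IM75} Y.~Imry and S.-K.~Ma, Random-field instability of the ordered
state of continuous symmetry, {\it Phys. Rev. Lett.} 35 (1975).

\bibitem[Jon90]{Jon90} P.~W.~Jones, Rectifiable sets and the traveling salesman
problem, {\it Invent. Math.} 102 (1990).

\bibitem[JR20]{JR20} C.~Janjigian and F.~Rassoul-Agha, Busemann functions and
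Gibbs measures in directed polymer models on $\Z^2$, {\it Ann. Probab.} 48 (2020).

\bibitem[JRS26]{JRS26} C.~Janjigian, F.~Rassoul-Agha, and T.~Sepp\"al\"ainen,
Rooted Gibbs-DLR measures in planar directed polymers, arXiv:2608.09881.

\bibitem[KM59]{KM59} S.~Karlin and J.~McGregor, Coincidence probabilities,
{\it Pacific J. Math.} 9 (1959).

\bibitem[LS89]{LS89} T.~Leighton and P.~Shor, Tight bounds for minimax grid
matching with applications to the average case analysis of algorithms,
{\it Combinatorica} 9 (1989).

\bibitem[NP95]{NP95} C.~M.~Newman and M.~S.~T.~Piza, Divergence of shape
fluctuations in two dimensions, {\it Ann. Probab.} 23 (1995).

\bibitem[RSS23]{RSS23} F.~Rassoul-Agha, T.~Sepp\"al\"ainen, and X.~Shen,
Coalescence and total-variation distance of semi-infinite inverse-gamma polymers,
arXiv:2305.10265.

\end{thebibliography}

\end{document}
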